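\documentclass[a4paper,reqno]{amsart}
\usepackage{mathtools,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\op}[1]{\operatorname{\mathsf{#1}}}
\newcommand{\patch}{\op{patch}}
\newcommand{\link}{\op{link}}
\newcommand{\comp}{\op{comp}}
\newcommand{\ext}{\op{ext}}
\newcommand{\bind}{\op{bind}}
\newcommand{\Lim}{\op{Lim}}
\newcommand{\lam}{\op{lam}}
\newcommand{\app}{\op{app}}
\newcommand{\Glue}{\op{Glue}}
\newcommand{\unglue}{\op{unglue}}
\newcommand{\Sec}{\operatorname{Sec}}
\newcommand{\Germ}{\operatorname{Germ}}
\newcommand{\germ}{\operatorname{germ}}
\newcommand{\GTy}{\mathrm{GTy}}
\newcommand{\CTy}{\mathrm{CTy}}
\newcommand{\CTT}{\mathrm{CTT}}
\newcommand{\CTTR}{\mathrm{CTT_R}}
\newcommand{\U}{\mathcal U}
\newcommand{\II}{\mathbb I}
\newcommand{\FF}{\mathbb F}
\newcommand{\GG}{\mathbb G}
\newcommand{\Nat}{\mathbb N}
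\newcommand{\Zero}{\mathbf 0}
\newcommand{\One}{\mathbf 1}
\newcommand{\defeq}{\mathrel{\vcentcolon\equiv}}
\newcommand{\sq}[1]{\lVert #1\rVert}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Propositional resizing in cubical type theory]{Propositional resizing in cubical type theory: Computation rules and canonicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give computation rules for Voevodsky's propositional resizing axioms in the presence of univalence. We extend cubical type theory with a propositional truncation that sends types of every size to the lowest universe and eliminates into propositions of every size. Its eliminator comes from a patching operation which, like Kan composition, computes by cases on type formers. In the resulting theory univalence and resizing are theorems, for an infinite hierarchy of universes. We prove that the theory satisfies canonicity: every closed term of type \(\Nat\) is judgementally equal to a unique numeral. It also has the existence property. In the sense of canonicity, this answers the question whether impredicative univalent foundations has a computational interpretation. The proof is by gluing. Its main difficulty is one of size, which we overcome with a L\"owenheim--Skolem argument.
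\end{abstract}

\maketitle

\section{Introduction}

In univalent foundations~\cite{HoTT} a proposition is a type with at most one element, so propositions come in as many sizes as types do. The \emph{resizing axioms}, which go back to Voevodsky~\cite{Voe11}, say that every proposition is equivalent to a small one and that the type of propositions is itself equivalent to a small type. They make powersets small, and so give access to the impredicative mathematics of an elementary topos.

Adding an axiom to type theory usually destroys \emph{canonicity}, the property that every closed natural number is judgementally equal to a numeral. For univalence this was repaired by cubical type theory~\cite{CCHM18,Hub19}. For resizing the problem has remained open. De Jong~\cite{dJ24} singles out the lack of a computational interpretation as a reason to develop domain theory, including Scott's \(D_\infty\), without resizing. Tosun~\cite{Tos26} gives the same reason for predicative locale theory and records that no computation rules are known. See also~\cite[Section~1.1]{dJE23}.

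This paper supplies such rules. We define an extension \(\CTTR\) of cubical type theory that proves resizing (Theorem~\ref{thm:resizing}), and we show that it satisfies canonicity and the existence property (Theorem~\ref{thm:canonicity}).

\subsection{Resizing}
The obvious attempt is to give each large proposition \(P\) a small copy, with maps \(\op{in}\) and \(\op{out}\) such that \(\op{out}(\op{in}x)\equiv x\). But the type of small contractible types is itself contractible and is closed under products. With this rule it would behave as a universe containing itself, in which the looping term of Girard's paradox~\cite{Hur95} can be written.

Our eliminator therefore does not simply return \(x\). Suppose that \(P\) is a proposition whose small truncation has an element. We equip every type \(A\) with an operation that \emph{patches} a function \(P\to A\) into an element of \(A\). Resizing follows by patching the identity on \(P\). Patching is pushed through the type formers until it reaches a type such as \(\Nat\), and only there is the element hidden in the truncation consulted. At a universe, the patch of a family \(F\) ought to be \(\Pi_{z:P}F\,z\). That type is too large, so we introduce a small substitute with a weaker \(\beta\)-rule.

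\subsection{Canonicity}
A gluing proof of canonicity assigns to each closed term a witness of its computability. The witnesses for a large proposition can form a large set, so the small truncation has to forget them, and yet patching needs them back. The axiom of choice gives a witness for each computable term, but there is no reason for these choices to commute with the face maps of cubes.

We do not try to make them commute. We make unrelated choices at every cube and close them under the operations of \(P\). This gives a countable subobject of \(P\), its \emph{core}. The core of a face may be smaller than the face of the core, but it is never larger, and this is enough. We require that patching depends only on the core, and prove that every type former preserves this requirement. This keeps both the universes and the substitute for the product small.

\subsection{Related work}
Resizing holds in the simplicial model, because excluded middle does~\cite{KL20}. It fails in Uemura's cubical assemblies~\cite{Uem19}. Swan~\cite{Swa22} constructs classifiers for double negation stable propositions in cubical sets. Impredicative sorts of strict propositions~\cite{GCST19,PT23} have good computational behaviour, but do not eliminate into all types with at most one element, which is what resizing demands. Canonicity for predicative cubical type theory is due to Huber~\cite{Hub19}.

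Several of our tools are taken from earlier work. We use the algebraic presentation of cubical type theory and the sconing argument of Coquand, Huber and Sattler~\cite{CHS22}, arranged in the style of Sterling's synthetic Tait computability~\cite{Ste21}, together with the treatment of fibrations and universes in~\cite{OP18,LOPS18}. Equipping types with a patching function, and patching the universe by a product, are ideas from the theory of lex modalities and from stack models~\cite{RSS20,CRS21}. There the covers are small, and patching is additional structure in a model. The trees of Section~\ref{sec:limits} follow the construction of higher inductive types in~\cite{CHM18}. What is new here are the computation rules for covers of arbitrary size and the use of cores.

\subsection{Scope}
We treat resizing up to equivalence, as in~\cite[Section~2.5]{dJ24}, and not Voevodsky's resizing \emph{rules}. As in~\cite{CHS22}, canonicity is a statement about judgemental equality in the initial model. The new equations are oriented computation and boundary rules; there is no rule of equality reflection. We do not prove normalisation of open terms, decidability of type checking, or termination of a particular evaluation strategy. Our metatheory is classical, and the proofs have not been formalised.

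\subsection{Organisation}
\begin{description}
\item[\normalfont Section~\ref{sec:foundations}] Cubical type theory and the metatheory.
\item[\normalfont Section~\ref{sec:rules}] The new rules and the proof of resizing.
\item[\normalfont Section~\ref{sec:glued}] The gluing construction.
\item[\normalfont Section~\ref{sec:cores}] Marked covers and their cores.
\item[\normalfont Section~\ref{sec:computability}] Patching in the glued model.
\item[\normalfont Section~\ref{sec:limits}] Small limits over large propositions.
\item[\normalfont Section~\ref{sec:canonicity}] Universes and the canonicity theorem.
\end{description}

\section{Foundations}\label{sec:foundations}

\subsection{Cubical type theory}
We write \(\CTT\) for the type theory of~\cite{CCHM18}, with De Morgan interval \(\II\) and face lattice \(\FF\). It has \(\Pi\)-, \(\Sigma\)-, path and Glue types with their \(\eta\)-rules. Every type has a level, levels are cumulative, and the universe \(\U_n\), of level \(n+1\), classifies the types of level \(n\). We leave coding and decoding implicit. We call \(\Zero\), \(\One\) and \(\Nat\) the \emph{basic types} and their closed constructor terms \emph{numerals}. Judgemental equality is written \(\equiv\). A partial element on \(\varphi:\FF\) is written \([\varphi\mapsto u]\), and \([\,]\) is the empty one.

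Composition \(\comp^iA\,[\varphi\mapsto u]\,u_0\) computes by the rules of~\cite{CCHM18}. We need the following facts about them.
\begin{enumerate}[(C1)]
\item Composition in \(\Pi_{z:P}F\,z\), applied to \(z\), is
\(\comp^i F(\tilde z\,i)\,[\varphi\mapsto u\,(\tilde z\,i)]\,(u_0\,(\tilde z\,0))\),
where \(\tilde z\) is a line ending at \(z\) that is obtained by composition in \(P\).
\item For a numeral \(k\) of a basic type \(K\) we have \(\comp^iK\,[\varphi\mapsto k]\,k\equiv k\).
\item The rule for composition in \(\Glue[\psi\mapsto(T,e)]\,A\) gives composition in \(T\) when \(\psi\) holds on the whole line.
\item Composition in a universe is a Glue type, whose equivalence is obtained by composition along the given partial line of types.
\end{enumerate}
We fix one of the usual derived operations that turn a map with a quasi-inverse into an equivalence.

We also include the identity types of~\cite[Section~9.1]{CCHM18}, whose eliminator computes judgementally. Their constructor forms a pair \((\omega,\psi)\) from a path \(\omega\) that is constant on \(\psi:\FF\). We add the projection \(\op{path}(\omega,\psi)\equiv\omega\). Binary sums are definable as \(A+B\defeq\Sigma_{n:\Nat}C\,n\), where \(C\,0\equiv A\), \(C\,1\equiv B\) and \(C\,(n+2)\equiv\Zero\).

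\subsection{Syntax}
Let \(\square\) be the De Morgan cube category. Following~\cite[Section~1]{CHS22}, a \emph{model} is a category with families internal to presheaves on \(\square\) that has the operations of the theory, stable under substitution and satisfying its equations. The \emph{syntax} is the initial model. So for each cube \(I\) there are contexts, types and terms with interval variables from \(I\), taken up to judgemental equality. A type or term is \emph{closed} if its context is empty; it may still contain interval variables.

A line at \(I\) is an element at \(I\times\II\), and a partial element is determined by its values on finitely many faces. Hence all operations, including those added below, are finitary, and the syntax is countable.

\subsection{Metatheory}
We work in ZFC with inaccessible cardinals \(\kappa_0<\kappa_1<\cdots\). We write \(V_n\) for \(V_{\kappa_n}\), assume that the syntax belongs to \(V_0\), and fix a well-order of \(\bigcup_nV_n\).

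\section{Computation rules for resizing}\label{sec:rules}

The theory \(\CTTR\) is obtained from \(\CTT\) by adding the operations and equations of Definitions~\ref{def:trunc}, \ref{def:patch}, \ref{def:lim} and~\ref{def:patch-rules}.

\begin{definition}[Small truncation, \(\sq A\)]\label{def:trunc}
For a type \(A\) of any level there is a type \(\sq A\) of level \(0\), with the following operations:
\begin{enumerate}[(i)]
\item \(|a|:\sq A\), for \(a:A\);
\item \(\ext[\varphi\mapsto s]\,r:\sq A\), for \(r:\sq A\) and a partial element \(s\) of \(\sq A\), equal to \(s\) on \(\varphi\);
\item \(\bind r\,k:\sq B\), for \(r:\sq A\) and \(k:A\to\sq B\).
\end{enumerate}
The computation rules are
\begin{align*}
\bind|a|\,k&\equiv k\,a,\\
\bind(\ext[\varphi\mapsto s]\,r)\,k&\equiv\ext[\varphi\mapsto\bind s\,k]\,(\bind r\,k),\\
\comp^i\sq A\,[\varphi\mapsto u]\,u_0&\equiv\ext[\varphi\mapsto u(1)]\,\bigl(\bind u_0\,(\lambda a.\,|\comp^iA\,[\,]\,a|)\bigr).
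\end{align*}
\end{definition}

The line \(\ext[i{=}0\mapsto r,\ i{=}1\mapsto r']\,r\) shows that \(\sq A\) is a proposition. So far it eliminates only into other truncations.

\begin{definition}[Cover, \(\patch\), \(\link\)]\label{def:patch}
A \emph{cover} \(c=(P,h,r)\) consists of a type \(P\) of any level, a term \(h:\Pi_{y,z:P}\op{Path}P\,y\,z\) and a term \(r:\sq P\). Given a cover, a type \(A\), a partial element \(u\) of \(A\) on \(\varphi\), and \(f:P\to A\) with \(f\equiv\lambda z.\,u\) on \(\varphi\), there is a term
\[
\patch^c_A[\varphi\mapsto u]\,f:A,\qquad\text{equal to \(u\) on \(\varphi\).}
\]
For \(z:P\) and \(i:\II\) we abbreviate
\[
\link^c_A[\varphi\mapsto u]\,f\,z\,i\defeq\patch^c_A[\varphi\mapsto u,\ i{=}0\mapsto f\,z]\,(\lambda y.\,f(h\,z\,y\,i)).
\]
\end{definition}

Thus \(\link\) is a line from \(f\,z\) to \(\patch^c_A[\varphi\mapsto u]\,f\) that is constantly \(u\) on \(\varphi\). We drop \(c\) and \(A\) when they are clear.

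For a family \(F\) over \(P\), a function \(g:\Pi_{z:P}F\,z\) and \(j:\II\), we further abbreviate
\begin{align*}
\rho^c(g,j)&\defeq\lambda z.\,\patch^c_{F z}[j{=}1\mapsto g\,z]\,\bigl(\lambda y.\,\comp^kF(h\,y\,z\,k)\,[j{=}1\mapsto g(h\,y\,z\,k)]\,(g\,y)\bigr),\\
L^cg&\defeq\lambda z.\,\patch^c_{F z}[\,]\,\bigl(\lambda y.\,\comp^kF(h\,y\,z\,k)\,[\,]\,(g\,y)\bigr).
\end{align*}
Then \(\rho(g,0)\equiv Lg\) and \(\rho(g,1)\equiv g\). The point of \(Lg\) is that it applies \(g\) only to a variable bound by \(\patch\).

\begin{definition}[Small limit, \(\Lim^cF\)]\label{def:lim}
For a cover \(c\) and a family \(F\) of types of level \(n\) over \(P\), there is a type \(\Lim^cF\) of level \(n\), whatever the level of \(P\). It has the following operations:
\begin{enumerate}[(i)]
\item \(\app l:\Pi_{z:P}F\,z\), for \(l:\Lim^cF\);
\item \(\lam[\varphi\mapsto l]\,g:\Lim^cF\), for \(g:\Pi_{z:P}F\,z\) and a partial element \(l\) with \(g\equiv\app l\) on \(\varphi\), equal to \(l\) on \(\varphi\).
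\end{enumerate}
The computation rules are
\begin{align}
\app(\lam[\varphi\mapsto l]\,g)&\equiv\lambda z.\,\comp^j(F\,z)\,[\varphi\mapsto\rho(\app l,j)\,z]\,(Lg\,z),\label{eq:app}\\
\comp^i(\Lim^cF)\,[\varphi\mapsto u]\,u_0&\equiv\lam[\varphi\mapsto u(1)]\,g_1,\label{eq:comp-lim}
\end{align}
where \(g_1\defeq\comp^i(\Pi_{z:P}F\,z)\,[\varphi\mapsto\app u]\,(\app u_0)\). In~\eqref{eq:comp-lim} both \(c\) and \(F\) may depend on \(i\).
\end{definition}

\begin{lemma}\label{lem:eB}
For every cover \(c\) and type \(B\) there is an equivalence \(e^c_B\) from \(B\) to \(\Lim^c(\lambda z.\,B)\).
\end{lemma}
\begin{proof}
Write \(\bar b\) for \(\lambda z.\,b\), and define
\begin{align*}
\op{to}b&\defeq\lam[\,]\,\bar b,\qquad\qquad\op{from}l\defeq\patch_B[\,]\,(\app l),\\
\alpha\,b\,i&\defeq\patch_B[i{=}1\mapsto b]\,\bigl(\lambda z.\,\comp^jB\,[i{=}1\mapsto\rho(\bar b,j)\,z]\,(L\bar b\,z)\bigr),\\
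\beta\,l\,i&\defeq\lam[i{=}1\mapsto l]\,\bigl(\lambda z.\,\link_B[\,]\,(\app l)\,z\,(1-i)\bigr).
\end{align*}
By~\eqref{eq:app}, the line \(\alpha\,b\) goes from \(\op{from}(\op{to}b)\) to \(b\). The line \(\beta\,l\) goes from \(\op{to}(\op{from}l)\) to \(l\). We let \(e^c_B\) be the equivalence obtained from \((\op{to},\op{from},\alpha,\beta)\).
\end{proof}

\begin{definition}[Patching at type formers]\label{def:patch-rules}
The term \(\patch^c_C[\varphi\mapsto u]\,f\) computes as follows, by cases on \(C\).
\begin{enumerate}[(i)]
\item\label{r:pi} For \(\Pi_{a:A}B\,a\) it is \(\lambda a.\,\patch_{B a}[\varphi\mapsto u\,a]\,(\lambda z.\,f\,z\,a)\).
\item\label{r:path} For paths from \(a_0\) to \(a_1\) over a line \(A\) it is
\[
\langle i\rangle\,\patch_{A i}[\varphi\mapsto u\,i,\ i{=}0\mapsto a_0,\ i{=}1\mapsto a_1]\,(\lambda z.\,f\,z\,i).
\]
\item\label{r:sigma} For \(\Sigma_{a:A}B\,a\) it is \((a,b)\), where, with subscripts for components,
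\begin{align*}
a&\defeq\patch_A[\varphi\mapsto u_1]\,f_1,\qquad q\defeq\link_A[\varphi\mapsto u_1]\,f_1,\\
b&\defeq\patch_{B a}[\varphi\mapsto u_2]\,\bigl(\lambda z.\,\comp^iB(q\,z\,i)\,[\varphi\mapsto u_2]\,(f_2\,z)\bigr).
\end{align*}
\item\label{r:glue} For \(\Glue[\psi\mapsto(T,e)]\,A\) it is \(\op{glue}[\psi\mapsto t]\,a\), where \(t\) and \(q\) are defined on \(\psi\) and
\begin{align*}
t&\defeq\patch_T[\varphi\mapsto u]\,f,\qquad q\defeq\link_T[\varphi\mapsto u]\,f,\\
f'\,z&\defeq\comp^iA\,[\varphi\mapsto\unglue u,\ \psi\mapsto e(q\,z\,i)]\,(\unglue(f\,z)),\\
a&\defeq\patch_A[\varphi\mapsto\unglue u,\ \psi\mapsto e\,t]\,f'.
\end{align*}
\item\label{r:id} For an identity type, when \(u\) is \((\omega,\psi)\), it is
\(\bigl(\patch[\varphi\mapsto\omega]\,(\op{path}\circ f),\ \varphi\wedge\psi\bigr)\).
\item\label{r:trunc} For \(\sq A\) it is \(\ext[\varphi\mapsto u]\,(\bind r\,f)\).
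\item\label{r:lim} For \(\Lim^{c'}F\), with \(c'\) any cover, it is
\[
\lam[\varphi\mapsto u]\,\bigl(\lambda z'.\,\patch^c_{F z'}[\varphi\mapsto\app u\,z']\,(\lambda z.\,\app(f\,z)\,z')\bigr).
\]
\item\label{r:univ} For \(\U_n\) it is \(\Glue[\varphi\mapsto(u,e^c_u)]\,(\Lim^cf)\).
\item\label{r:basic} For a basic type \(K\) it computes by cases on \(r\). Writing \(\patch^r\) for \(\patch^{(P,h,r)}_K\),
\begin{align*}
\patch^{|x|}[\varphi\mapsto u]\,f&\equiv f\,x,\\
\patch^{\ext[\psi\mapsto s]\,r}[\varphi\mapsto u]\,f&\equiv\comp^iK\,[\varphi\mapsto u,\ \psi\mapsto\pi\,i]\,(\patch^r[\varphi\mapsto u]\,f),
\end{align*}
where, on \(\psi\),
\[
\pi\,i\defeq\patch^r\bigl[\varphi\mapsto u,\ i{=}1\mapsto\patch^s[\varphi\mapsto u]\,f\bigr]\,(\lambda z.\,\link^s[\varphi\mapsto u]\,f\,z\,i).
\]
\end{enumerate}
\end{definition}

\begin{remark}\label{rem:boundary}
The right-hand sides are well typed because of the boundary of \(\link\). In~\eqref{r:sigma} we have \(q\,z\,0\equiv f_1\,z\) and \(q\,z\,1\equiv a\). In~\eqref{r:glue}, on \(\psi\), we have \(e(q\,z\,0)\equiv\unglue(f\,z)\) and \(f'\,z\equiv e\,t\). In~\eqref{r:basic} the line \(\pi\) goes from the patch for \(r\) to the patch for \(s\), and is constantly \(u\) on \(\varphi\). Moreover, the boundary and \(\eta\)-rules show that each right-hand side equals \(u\) on \(\varphi\), and that the right-hand side of~\eqref{r:glue} equals \(\patch_T[\varphi\mapsto u]\,f\) on \(\psi\).
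\end{remark}

\begin{theorem}[Resizing]\label{thm:resizing}
The theory \(\CTTR\) proves univalence, together with the following statements for every \(n\).
\begin{enumerate}[(i)]
\item Every proposition \(P:\U_n\) is equivalent to \(\sq P:\U_0\).
\item Every map from a type \(A\) to a proposition in \(\U_n\) factors through \(\sq A\).
\item The type \(\Omega_n\) of propositions in \(\U_n\) is equivalent to \(\Omega_0:\U_1\).
\end{enumerate}
\end{theorem}
\begin{proof}
Univalence is a theorem of \(\CTT\). If \(h\) shows that \(P\) is a proposition, put \(\op{out}r\defeq\patch^{(P,h,r)}_P[\,]\,(\lambda z.\,z)\). Now \(|{-}|\) and \(\op{out}\) are maps in both directions between two propositions, which gives~(i). For~(ii), extend \(f:A\to P\) by \(r\mapsto\op{out}(\bind r\,(\lambda a.\,|f\,a|))\). For~(iii), the map \(P\mapsto\sq P\) is inverse to the inclusion \(\Omega_0\to\Omega_n\), by~(i) and univalence.
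\end{proof}

\begin{example}
Suppose that \(P\defeq\Sigma_{n:\Nat}A\,n\) is a large proposition. Rules~\eqref{r:sigma} and~\eqref{r:basic} give
\[
\op{pr}_1(\op{out}|(k,a)|)\equiv\patch_\Nat^{|(k,a)|}[\,]\,\op{pr}_1\equiv k.
\]
If instead \(P\) has the form \(\Sigma_{X:\U_0}A\,X\), then the first component of \(\op{out}|(X,a)|\) computes to \(\Glue[\,]\,(\Lim^c\op{pr}_1)\), which is only equivalent to \(X\).
\end{example}

\section{Glued types}\label{sec:glued}

We now build a model of \(\CTTR\) over its syntax. Apart from the treatment of the truncation, this section is standard~\cite{CHS22,Ste21}.

\begin{definition}[Stages, \(\GG\)]
The category \(\GG\) has two kinds of objects. The \emph{syntactic stages} are pairs \((I,\Gamma)\) of a cube and a context of \(\CTTR\) at \(I\). The \emph{semantic stages} are the cubes \(I\). A morphism \((J,\Delta)\to(I,\Gamma)\) is a map \(\sigma:J\to I\) together with a substitution \(\Delta\to\Gamma\sigma\). A morphism from \(J\) or from \((J,\Delta)\) to \(I\) is a map \(J\to I\). There are no morphisms from semantic to syntactic stages.
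\end{definition}

A presheaf on \(\GG\) consists of a presheaf on the syntactic stages, a cubical set, and a natural map \(x\mapsto x^\circ\) from the value at \(I\) to the value at \(I\) with the empty context. The category \(\GG\) is countable. We pull \(\II\) and \(\FF\) back along the projection \(\GG\to\square\). For each stage \(X\) the product \(X\times\II\) is again a stage. A partial element at \(X\) is determined by its values on finitely many faces, and these are semantic stages if \(X\) is.

The syntax gives presheaves of types and terms on the syntactic stages. Context extension represents the terms of a type. So, at syntactic stages, an operation of the theory that binds a variable is an operation on functions in the internal language of presheaves.

\begin{definition}[Glued type, \(\GTy_n\)]
A \emph{glued type} \(A\) of level \(n\) at a stage \(X\) consists of:
\begin{enumerate}[(i)]
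\item a syntactic type \(A^\circ\) of level \(n\) at \(X\), closed if \(X\) is semantic;
\item a presheaf \(A\) on \(\GG/X\) with values in \(V_n\), equal at syntactic stages to the presheaf of terms of \(A^\circ\);
\item a composition operation for \(A\) along every line \(Y\times\II\to X\), natural in \(Y\) and equal to the syntactic composition when \(Y\) is syntactic.
\end{enumerate}
These form a presheaf \(\GTy_n\), and \(\GTy_n\subseteq\GTy_{n+1}\).
\end{definition}

At a syntactic stage a glued type is just a type. At a semantic stage, we call an element \(a\) of \(A\) a \emph{witness} for the closed term \(a^\circ\). By \emph{interpreting} an operation of the theory we mean giving a corresponding natural operation on glued types and their elements that is the syntactic one at syntactic stages. Bound variables are read as internal functions.

\begin{remark}[Definition by a computation rule]\label{rem:by-rule}
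Suppose that all operations on the right-hand side of a computation rule have been interpreted. We may then interpret the left-hand side by the right-hand side. The result is natural, it is the syntactic operation at syntactic stages because the rule holds in the syntax, and it satisfies the rule by definition.
\end{remark}

\begin{proposition}\label{prop:standard}
Glued types interpret \(\Pi\)-, \(\Sigma\)-, path, Glue, identity and basic types, with all their operations and equations from \(\CTT\).
\end{proposition}
\begin{proof}
For \(\Pi\)-, \(\Sigma\)- and path types take the presheaves of dependent functions, of pairs, and of lines with the given endpoints. For Glue take the pairs of an element \(a\) of \(A\) and a partial element \(t\) of \(T\) with \(e\,t=a\) on \(\psi\). By the \(\beta\)- and \(\eta\)-rules, these presheaves are isomorphic at syntactic stages to the presheaves of terms. The last one is also isomorphic to \(T\) where \(\psi\) holds, and the two isomorphisms agree where both apply. We replace the sets at these stages by their isomorphic copies, as in~\cite{OP18}. Composition is defined by Remark~\ref{rem:by-rule}. By~(C3), the Glue type equals \(T\) as a glued type when \(\psi=1\).

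For a basic type, the value at each semantic stage is the set of numerals, with identities as restriction maps. Composition returns its base element, which agrees with the syntax by~(C2), and the eliminator is defined by recursion. For an identity type, the value at a semantic stage is the set of pairs \((\omega,\psi)\), with \(\omega\) an element of the glued path type that is constant on \(\psi\). Its operations are given at semantic stages by their computation rules.
\end{proof}

\begin{definition}[Good term]
Let \(A\) be a glued type at \(X\). Simultaneously for all \(\sigma:J\to X\) with \(J\) semantic, we inductively define the closed terms of \(\sq{A^\circ\sigma}\) that are \emph{good at \(\sigma\)}:
\begin{enumerate}[(i)]
\item \(|a^\circ|\) is good for every \(a\in A(\sigma)\);
\item \(\ext[\varphi\mapsto s]\,r\) is good if \(r\) is, and \(s\tau\) is good at \(\sigma\tau\) for every map of cubes \(\tau\) with \(\varphi\tau=1\).
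\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:trunc}
Taking the good terms as the value at semantic stages interprets Definition~\ref{def:trunc}, with \(\sq A\) in \(\GTy_0\). If some term is good at \(\sigma\), then \(A(\sigma)\) is nonempty.
\end{lemma}
\begin{proof}
Three inductions on goodness show that restrictions of good terms are good, that \(\bind r\,k^\circ\) is good whenever \(r\) is good and \(k\) is a map \(A\to\sq B\), and that the last claim holds. The operations \(|{-}|\) and \(\ext\) produce good terms by definition. Composition is defined by Remark~\ref{rem:by-rule}. Every value of the presheaf is a set of terms. So it lies in \(V_0\), and the equations are inherited from the syntax.
\end{proof}

\section{Marked covers and cores}\label{sec:cores}

\begin{definition}[Marked cover]
A \emph{marked cover} \(c=(P,h,r,M)\) at a stage \(X\) consists of a glued type \(P\) of any level, elements \(h\) and \(r\) of the glued types \(\Pi_{y,z:P}\op{Path}P\,y\,z\) and \(\sq P\), and a \emph{marking} \(M\). The marking gives, for each \(\sigma:J\to X\) with \(J\) semantic, a subset \(M_\sigma\subseteq P(\sigma)\) containing exactly one witness for each term that has a witness in \(P(\sigma)\).
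\end{definition}

We do \emph{not} ask that restrictions of marked elements are marked. Marked covers nevertheless form a presheaf, with \((M\sigma)_\tau=M_{\sigma\tau}\). At a syntactic stage a marked cover is just a cover.

\begin{example}[Canonical marking]\label{ex:marking}
Mark the least witness of each term in our fixed well-order. This marking commutes with restriction of \(P\), because \((P\sigma)(\tau)=P(\sigma\tau)\).
\end{example}

\begin{definition}[Embedding]
Let \(c'\) and \(c\) be marked covers at \(X\) over the same syntactic cover. An \emph{embedding} \(m:c'\to c\) is an injective natural map \(P'\to P\) that is the identity at syntactic stages, commutes with \(h\) and with composition, and satisfies \(m(M'_\sigma)=M_\sigma\) for all \(\sigma\).
\end{definition}

Embeddings are closed under composition and under restriction. At a syntactic stage the only embeddings are identities.

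\begin{lemma}[Cores]\label{lem:core}
To every marked cover \(c\) at a semantic stage \(I\) we can assign a marked cover \(c^\flat\) and an embedding \(\iota_c:c^\flat\to c\) such that:
\begin{enumerate}[(i)]
\item the values of \(P^\flat\) are countable sets in \(V_0\);
\item there are at most \(2^{\aleph_0}\) marked covers of the form \(c^\flat\);
\item if \(m:c'\to c\) is an embedding, then \(c'^\flat=c^\flat\) and \(m\circ\iota_{c'}=\iota_c\).
\end{enumerate}
\end{lemma}
\begin{proof}
Call a subpresheaf of \(P\) \emph{closed} if it contains all elements at syntactic stages and all marked elements, and is closed under \(h\) and composition. The \emph{core} of \(c\) is the least closed subpresheaf. It is countable, since it has countably many generators and is generated by countably many finitary operations. Because it contains the marked elements, the same terms have witnesses in the core as in \(P\). Hence it has the same good terms, and \(M\) is a marking of it. So the core is a marked cover and its inclusion is an embedding.

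Let \(m:c'\to c\) be an embedding. Inverse images under \(m\) of closed subpresheaves are closed. So are direct images: by injectivity, a composition problem in the image comes from one in the domain. Therefore \(m\) restricts to an isomorphism of cores. Next, two embeddings with the same domain and codomain agree on marked elements, since a term has only one marked witness. Their equaliser is thus closed, and they agree on the core.

Cores are countable structures, so they fall into at most \(2^{\aleph_0}\) isomorphism classes. Choose in each class a representative whose values at semantic stages are subsets of \(\omega\). Let \(c^\flat\) represent the core of \(c\), and let \(\iota_c\) be the unique embedding \(c^\flat\to c\). The previous paragraph gives~(iii).
\end{proof}

In general \((c\sigma)^\flat\) is not isomorphic to \(c^\flat\sigma\). But \(c^\flat\sigma\) embeds in \(c\sigma\), so~(iii) gives \((c\sigma)^\flat=(c^\flat\sigma)^\flat\). This will take the place of naturality.

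\section{Computability types}\label{sec:computability}

\begin{definition}[Patching structure, computability type, \(\CTy_n\)]
A \emph{patching structure} on a glued type \(A\) at \(X\) takes a morphism \(\sigma:Y\to X\), a marked cover \(c\) at \(Y\), a partial element \(u\) of \(A\sigma\) on \(\varphi\in\FF(Y)\), and a natural map \(f:P\to A\sigma\) that is constantly \(u\) on \(\varphi\). It returns an element \(\patch^c[\varphi\mapsto u]\,f\in A(\sigma)\), subject to the following conditions.
\begin{enumerate}[(P1)]
\item It is natural in \(Y\), and it returns \(u\) when \(\varphi=1\).
\item It is the syntactic operation when \(Y\) is syntactic.
\item For every embedding \(m:c'\to c\) we have
\[
\patch^c[\varphi\mapsto u]\,f=\patch^{c'}[\varphi\mapsto u]\,(f\circ m).
\]
\end{enumerate}
A \emph{computability type} is a glued type with a patching structure. Those of level \(n\) form a presheaf \(\CTy_n\), and \(\CTy_n\subseteq\CTy_{n+1}\).
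\end{definition}

By~(P2), a computability type at a syntactic stage is just a type. The definition is not circular, since a marked cover involves only a glued type. It does quantify over marked covers of all levels, and~(P3) makes this harmless.

\begin{lemma}\label{lem:size}
Each set \(\CTy_n(I)\) has cardinality at most \(\kappa_n\).
\end{lemma}
\begin{proof}
Since \(\GG\) is countable and \(\kappa_n\) is inaccessible, \(\GTy_n(I)\) has at most \(\kappa_n\) elements. By~(P2) and~(P3), a patching structure on one of them is determined by its values at marked covers of the form \(c^\flat\). By Lemma~\ref{lem:core} there are fewer than \(\kappa_n\) arguments \((\sigma,c^\flat,\varphi,u,f)\). So there are fewer than \(\kappa_n\) patching structures on each glued type.
\end{proof}

The formula for \(\link\) makes sense for any marked cover and computability type. An embedding \(m:c'\to c\) commutes with \(h\), so~(P3) gives, for \(z\) in \(P'\),
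\begin{equation}\label{eq:link}
\link^c[\varphi\mapsto u]\,f\,(m\,z)\,i=\link^{c'}[\varphi\mapsto u]\,(f\circ m)\,z\,i.
\end{equation}

\begin{proposition}\label{prop:formers}
Rules \eqref{r:pi}--\eqref{r:trunc} of Definition~\ref{def:patch-rules} lift the \(\Pi\)-, path, \(\Sigma\)-, Glue, identity and truncation type formers to computability types. When \(\psi=1\), the Glue type equals \(T\) as a computability type.
\end{proposition}
\begin{proof}
We use the rules as definitions, with the given marked cover throughout. For identity types we do so at semantic stages, where every partial element has the form \((\omega,\psi)\). Conditions~(P1) and~(P2) and the last claim follow from Remarks~\ref{rem:boundary} and~\ref{rem:by-rule}.

For~(P3), replace \((c,f)\) by \((c',f\circ m)\). Each of \eqref{r:pi}, \eqref{r:path} and~\eqref{r:id} contains a single patch, whose argument is thereby precomposed with \(m\). Its value is unchanged by~(P3) for the component type. In~\eqref{r:sigma}, the element \(a\) is unchanged by~(P3) for \(A\). By~\eqref{eq:link} the argument of the second patch is precomposed with \(m\), so \(b\) is unchanged by~(P3) for \(B\,a\). In~\eqref{r:glue}, likewise, \(t\) is unchanged and \(f'\) becomes \(f'\circ m\), so \(a\) is unchanged. In~\eqref{r:trunc} the value is a term that depends only on the underlying syntax, and \(m\) does not change this.
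\end{proof}

\begin{lemma}\label{lem:numeral}
Let \(c=(P,h,r,M)\) be a marked cover at \(I\), let \(k\) be a numeral of a basic type \(K\), and let \(f:P^\circ\to K\) be a closed term. Suppose that \((f\sigma)\,z^\circ\equiv k\) for all \(\sigma:J\to I\) and \(z\in P(\sigma)\). Then every well-typed closed term \(\patch^r[\varphi\mapsto u]\,f\) equals \(k\).
\end{lemma}
\begin{proof}
The type \(P\) has a witness at \(I\) by Lemma~\ref{lem:trunc}, so \(u\equiv k\) on \(\varphi\). We use induction on the goodness of \(r\), proving the statement for \(r\) and all its restrictions, and for all \(f\), \(\varphi\) and \(u\).

If \(r\) is \(|z^\circ|\), then the term equals \(f\,z^\circ\equiv k\). Now let \(r\) be \(\ext[\psi\mapsto s]\,r_0\). The induction hypothesis gives \(\patch^{r_0}[\varphi\mapsto u]\,f\equiv k\). Consider a semantic stage at which \(\psi\) holds, an element \(i\) of \(\II\) and a witness \(z\) there. The function \(\lambda y.\,f(h^\circ z^\circ y\,i)\) satisfies the hypothesis of the lemma, because \(h\,z\,y\,i\) is a witness whenever \(y\) is. Hence \(\link^s[\varphi\mapsto u]\,f\,z^\circ\,i\equiv k\) by the induction hypothesis for \(s\). This says that the function patched in \(\pi\,i\) satisfies the hypothesis as well. So \(\pi\,i\equiv k\) by the induction hypothesis for \(r_0\). Rule~\eqref{r:basic} now reduces our term to \(\comp^iK\,[\varphi\vee\psi\mapsto k]\,k\), which is \(k\) by~(C2). Restrictions of \(r\) have the same form as \(r\), so the argument applies to them too.
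\end{proof}

\begin{proposition}\label{prop:basic}
Each basic type \(K\) has a patching structure that satisfies rule~\eqref{r:basic}.
\end{proposition}
\begin{proof}
Let \(c\) and \(f:P\to K\) be given at a semantic stage. There is a witness \(z_0\) of \(P\) at this stage, and \(h\) joins any witness at a later semantic stage to the restriction of \(z_0\). The restriction maps of \(K\) between semantic stages are identities, so \(f\) takes a single value \(k\) on all witnesses. We define the patch to be \(k\). At syntactic stages we take the syntactic operation.

This is natural between semantic stages, and Lemma~\ref{lem:numeral} gives naturality for \((-)^\circ\). If \(\varphi=1\), then \(k=f\,z_0=u\). The map \(f\circ m\) has the same value as \(f\), which gives~(P3). Both sides of each equation in~\eqref{r:basic} equal \(k\) at a semantic stage.
\end{proof}

\section{Small limits}\label{sec:limits}

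Throughout this section, \(c\) is a marked cover at a semantic stage \(I\), and \(F:P\to\CTy_n\) is a natural family. We write \(\Sec(c,F)\) for the set of elements at \(I\) of the glued type \(\Pi_{z:P}F\,z\). This set need not belong to \(V_n\). We construct a computability type \(\Lim^cF\) of level \(n\), and show that it depends only on the restriction of \(F\) to the core.

\begin{definition}[Germ]
We put \(\Germ(c,F)=\Sec(c^\flat,F\circ\iota_c)\). The \emph{germ} of \(g\in\Sec(c,F)\) is \(\germ g=g\circ\iota_c\).
\end{definition}

By Lemma~\ref{lem:core} the set \(\Germ(c,F)\) belongs to \(V_n\), and for an embedding \(m:c'\to c\) we have
\begin{equation}\label{eq:germ}
\Germ(c',F\circ m)=\Germ(c,F),\qquad\germ(g\circ m)=\germ g.
\end{equation}
Let \(d\) be a germ and \(\sigma:J\to I\). The ordinary restriction \(d\sigma\) is a section over \(c^\flat\sigma\), which embeds in \(c\sigma\). So we may define
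\[
d\cdot\sigma=\germ(d\sigma)\in\Germ(c\sigma,F\sigma).
\]
From~\eqref{eq:germ} we get \((\germ g)\cdot\sigma=\germ(g\sigma)\). Since \(\iota_{c^\flat}\) is the identity, it follows that this action is functorial. Taking germs does not change the underlying closed term.

The next lemma says that \(Lg\) can be recovered, on all of \(P\), from the germ of \(g\).

\begin{lemma}\label{lem:L}
There are maps \(\hat L^c:\Germ(c,F)\to\Sec(c,F)\) such that:
\begin{enumerate}[(i)]
\item \(\hat L^c(\germ g)=L^cg\);
\item \((\hat L^cd)\sigma=\hat L^{c\sigma}(d\cdot\sigma)\) and \((\hat L^cd)^\circ=L(d^\circ)\);
\item for an embedding \(m:c'\to c\), we have \((\hat L^cd)\circ m=\hat L^{c'}d\).
\end{enumerate}
Moreover, \(\rho^c(g,j)\circ m=\rho^{c'}(g\circ m,j)\) for every embedding \(m:c'\to c\).
\end{lemma}
\begin{proof}
For an embedding \(m:c'\to c\) and \(d\in\Sec(c',F\circ m)\), define
\[
L_md=\lambda(z:P).\,\patch^{c'}_{F z}[\,]\,\bigl(\lambda(y:P').\,\comp^kF(h\,(m\,y)\,z\,k)\,[\,]\,(d\,y)\bigr),
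\]
and let \(\hat L^c=L_{\iota_c}\). Condition~(P3) for the types \(F\,z\), applied to \(\iota_{c'}\), gives
\[
L_md=\hat L^c(\germ d).
\]
Taking \(m\) to be the identity gives~(i). Taking \(m\) to be \(\iota_c\sigma\) gives
\((\hat L^cd)\sigma=L_{\iota_c\sigma}(d\sigma)=\hat L^{c\sigma}(d\cdot\sigma)\).
The other half of~(ii) holds because embeddings are identities at syntactic stages. For~(iii), note that \(h\,(\iota_c\,y)\,(m\,z)\,k=m(h'\,(\iota_{c'}\,y)\,z\,k)\). For the last claim, evaluate \(\rho^c(g,j)\) at \(m\,z\), use~(P3) to pass from \(c\) to \(c'\), and then use that \(m\) commutes with \(h\).
\end{proof}

A germ on a face need not be defined on the whole restriction of the core to that face. So we cannot compose germs pointwise. Instead we store boundaries separately.

\begin{definition}[Tree]
A \emph{tree} for \((c,F)\) is, inductively, a triple \(t=(\varphi,d,(t_\sigma)_\sigma)\). Here \(\varphi\in\FF(I)\) is different from \(1\), \(d\in\Germ(c,F)\), and \(t_\sigma\) is a tree for \((c\sigma,F\sigma)\) for each \(\sigma:J\to I\) with \(\varphi\sigma=1\). Its restrictions are
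\[
t\cdot\sigma=\begin{cases}t_\sigma&\text{if }\varphi\sigma=1,\\(\varphi\sigma,\ d\cdot\sigma,\ (t_{\sigma\tau})_\tau)&\text{otherwise.}\end{cases}
\]
\end{definition}

Trees are well founded and countably branching, and their labels come from countably many sets in \(V_n\). So the set of trees belongs to \(V_n\).

\begin{lemma}[Valid trees]\label{lem:valid}
The following clauses define the \emph{valid} trees and, for each valid \(t\), a section \(\app t\in\Sec(c,F)\) and a closed term \(t^\circ\) of the syntactic type \(\Lim^cF\). The tree \(t=(\varphi,d,(t_\sigma))\) is valid if every \(t_\sigma\) is valid and
\[
t_\sigma\cdot\tau=t_{\sigma\tau},\qquad\germ(\app t_\sigma)=d\cdot\sigma.
\]
In that case, with \(v\) the partial element \((\app t_\sigma)_\sigma\),
\[
\app t=\lambda z.\,\comp^j(F\,z)\,[\varphi\mapsto\rho(v,j)\,z]\,(\hat Ld\,z),\qquad
t^\circ=\lam[\varphi\mapsto(t_\sigma^\circ)_\sigma]\,d^\circ.
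\]
Restriction preserves validity, is functorial on valid trees, and commutes with \(\app\) and \((-)^\circ\). Furthermore, \((\app t)^\circ=\app(t^\circ)\).
\end{lemma}
\begin{proof}
We make the definition and prove the claims together, by induction on height. Let \(t\) satisfy the conditions for validity. By the induction hypothesis the families \((\app t_\sigma)\) and \((t_\sigma^\circ)\) commute with restriction, so they are partial elements. On \(\varphi\) we have \(\rho(v,0)=Lv=\hat Ld\), by Lemma~\ref{lem:L}(i) and~(ii). Hence \(\app t\) is well defined. Also \(d^\circ\sigma=(\app t_\sigma)^\circ=\app(t_\sigma^\circ)\), so \(t^\circ\) is well typed. The equation \((\app t)^\circ=\app(t^\circ)\) is then the syntactic rule~\eqref{eq:app}.

If \(\varphi\sigma=1\), then \(t\cdot\sigma=t_\sigma\) is valid, and the boundary rules give \((\app t)\sigma=\app t_\sigma\) and \(t^\circ\sigma=t^\circ_\sigma\). Otherwise, the validity conditions for \(t\cdot\sigma\) are among those for \(t\), and both formulas commute with restriction by Lemma~\ref{lem:L}(ii). Finally, \((t\cdot\sigma)\cdot\tau=t\cdot(\sigma\tau)\) holds by validity if \(\varphi\sigma=1\), and by the definition of restriction otherwise.
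\end{proof}

\begin{proposition}\label{prop:lim}
There is a computability type \(\Lim^cF\) of level \(n\), natural in \((c,F)\), that interprets Definition~\ref{def:lim} and satisfies rule~\eqref{r:lim} of Definition~\ref{def:patch-rules}.
\end{proposition}
\begin{proof}
Its value at \(\sigma:J\to I\) is the set of valid trees for \((c\sigma,F\sigma)\), and at syntactic stages it is given by the syntax. By Lemma~\ref{lem:valid} this is a presheaf with values in \(V_n\), on which \(\app\) is interpreted. At a semantic stage, let \(\lam[\varphi\mapsto l]\,g\) be \(l\) if \(\varphi=1\), and the tree \((\varphi,\germ g,(l\sigma)_\sigma)\) otherwise. This tree is valid because \(g=\app l\) on \(\varphi\). The operation is natural and lies over the syntactic one. It satisfies~\eqref{eq:app} by Lemma~\ref{lem:L}(i).

Composition and patching are defined by Remark~\ref{rem:by-rule}, from~\eqref{eq:comp-lim} and rule~\eqref{r:lim}. Condition~(P3) follows from~(P3) for the types \(F\,z\).
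\end{proof}

\begin{proposition}[Invariance]\label{prop:invariance}
For every embedding \(m:c'\to c\) we have \(\Lim^{c'}(F\circ m)=\Lim^cF\) as computability types. Moreover,
\begin{equation}\label{eq:inv}
\app^{c'}t=(\app^ct)\circ m,\qquad\lam^{c'}[\varphi\mapsto l]\,(g\circ m)=\lam^c[\varphi\mapsto l]\,g.
\end{equation}
\end{proposition}
\begin{proof}
By~\eqref{eq:germ}, applied to all restrictions of \(m\), the two pairs have the same trees with the same restriction maps. We show by induction on height that they have the same valid trees and that the first equation holds. If this is true of the \(t_\sigma\), then \(\app^{c'}t_\sigma\) and \(\app^ct_\sigma\) have the same germ, so the two validity conditions for \(t\) coincide. Evaluating the formula for \(\app^ct\) at \(m\,z\) gives the formula for \(\app^{c'}t\) at \(z\), by the last two claims of Lemma~\ref{lem:L}. The terms \(t^\circ\) agree as well, so the two presheaves are equal. The second equation follows from~\eqref{eq:germ}.

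Since \(m\) commutes with composition, it commutes with the formation of the line \(\tilde z\) in~(C1). So precomposition with \(m\) commutes with composition in the two \(\Pi\)-types. By~\eqref{eq:inv}, the right-hand side of~\eqref{eq:comp-lim} therefore has the same value for \(c'\) as for \(c\). In rule~\eqref{r:lim} the argument of \(\lam\) is defined pointwise from \(\app\). So by~\eqref{eq:inv} the patching structures are equal too.
\end{proof}

\section{Universes and canonicity}\label{sec:canonicity}

\begin{proposition}\label{prop:universe}
For every \(n\) there is a computability type of level \(n+1\) over \(\U_n\) whose presheaf is isomorphic to \(\CTy_n\), and which satisfies the rules for composition and patching in \(\U_n\).
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:size}, the presheaf \(\CTy_n\) has an isomorphic copy with values in \(V_{n+1}\). We take its values at syntactic stages to be the terms of \(\U_n\), with coding as the isomorphism. Composition is defined by its rule~(C4). This has the right boundary because of the last claim of Proposition~\ref{prop:formers}.

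Patching is defined by rule~\eqref{r:univ}:
\[
\patch^c[\varphi\mapsto B]\,F=\Glue[\varphi\mapsto(B,e^c_B)]\,(\Lim^cF).
\]
This belongs to \(\CTy_n\) by Propositions~\ref{prop:formers} and~\ref{prop:lim}, and it satisfies~(P1) and~(P2). For~(P3), let \(m:c'\to c\) be an embedding. Proposition~\ref{prop:invariance} gives \(\Lim^{c'}(F\circ m)=\Lim^cF\), so it remains to prove \(e^{c'}_B=e^c_B\). This equivalence is obtained by a fixed operation from the two types and the four terms of Lemma~\ref{lem:eB}, so we compare those terms.
\begin{itemize}
\item The maps \(\op{to}\) agree by the second equation of~\eqref{eq:inv}.
\item The maps \(\op{from}\) agree by the first equation of~\eqref{eq:inv} and~(P3) for \(B\).
\item The homotopies \(\alpha\) agree by the last claim of Lemma~\ref{lem:L} and~(P3) for \(B\).
\item The homotopies \(\beta\) agree by~\eqref{eq:link} and~\eqref{eq:inv}.\qedhere
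\end{itemize}
\end{proof}

\begin{proposition}\label{prop:fundamental}
To every closed type \(A\) of \(\CTTR\) at \(I\) we can assign a computability type \(A^*\) over \(A\), and to every closed term \(a:A\) a witness \(a^*\) for \(a\) in \(A^*\), in a way that preserves the operations of the theory.
\end{proposition}
\begin{proof}
Where an operation takes a cover \((P,h,r)\) as an argument, forget the patching structure of \(P\) and use the canonical marking of Example~\ref{ex:marking}. This is natural, and the marking depends only on \(P\). With this convention, Lemma~\ref{lem:trunc} and Propositions~\ref{prop:standard}, \ref{prop:formers}, \ref{prop:basic}, \ref{prop:lim} and~\ref{prop:universe} interpret every operation of \(\CTTR\) on computability types and verify every equation. The type formers commute with the inclusions \(\CTy_n\subseteq\CTy_{n+1}\).

We assemble these operations into a model. A context at \(I\) consists of a syntactic context \(\Gamma\), a presheaf \(\Gamma^*\) on \(\GG/I\) with values in some \(V_n\), and an isomorphism, at syntactic stages, between \(\Gamma^*\) and the presheaf of substitutions into \(\Gamma\). Substitutions are natural maps. Types of level \(n\) are natural maps \(\Gamma^*\to\CTy_n\), terms are sections, and context extension is the dependent sum. The empty context is the terminal presheaf. A map \(J\to I\) acts by restriction to \(\GG/J\). Under this action a line over \(\Gamma^*\) is an element over \(\Gamma^*\times\II\), and a partial element is an element over the part of \(\Gamma^*\) where its face formula holds. So the operations above, applied pointwise, make this a model of \(\CTTR\).

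Restriction to syntactic stages and the Yoneda lemma give a morphism from this model to the syntax. By initiality it has a section. Its action in the empty context is the required assignment.
\end{proof}

\begin{theorem}[Canonicity]\label{thm:canonicity}
The following hold in \(\CTTR\).
\begin{enumerate}[(i)]
\item Every closed term of type \(\Nat\) is judgementally equal to exactly one numeral.
\item There is no closed term of type \(\Zero\).
\item If there is a closed term of type \(\sq A\), then there is a closed term of type \(A\).
\end{enumerate}
\end{theorem}
\begin{proof}
For closed \(t:\Nat\), the witness \(t^*\) is a numeral \(k\) whose underlying term is \(t\). That is, \(t\equiv k\). If also \(t\equiv k'\), then \(k=t^*=(k')^*=k'\), since zero and successor are preserved. This proves~(i). The type \(\Zero\) has no witnesses, which proves~(ii). For closed \(r:\sq A\), the existence of \(r^*\) says that \(r\) is good. By Lemma~\ref{lem:trunc}, \(A^*\) then has a witness \(a\), and \(a^\circ\) is a closed term of \(A\).
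\end{proof}

\begin{corollary}\label{cor:uf}
Consider intensional Martin-L\"of type theory with \(\Pi\)-, \(\Sigma\)- and identity types, binary sums, \(\Zero\), \(\One\), \(\Nat\), a countable hierarchy of universes, and propositional truncations as in~\cite[Section~2.4]{dJ24}. Add univalence, the axiom that every proposition is equivalent to one in the lowest universe, and the axiom that the type of propositions of each universe is equivalent to a type in the lowest universe. This theory has an interpretation in \(\CTTR\), under which every closed term of type \(\Nat\) is judgementally equal to a unique numeral.
\end{corollary}
\begin{proof}
Interpret the \(n\)-th universe by \(\U_{n+1}\), and the other type formers by themselves. The identity types of \(\CTT\) are equivalent to path types, so Theorem~\ref{thm:resizing} provides terms for the truncations and for all the axioms. Now apply Theorem~\ref{thm:canonicity}.
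\end{proof}

\begin{remark}
Derivable equations are recursively enumerable, so the numeral can be computed from the term. Parts~(i) and~(iii) of the theorem also give the usual consequences. A closed proof of \(\exists_{n:\Nat}A\,n\) yields a numeral \(k\) and a closed proof of \(A\,k\), and a closed proof of a disjunction yields a closed proof of one of the disjuncts.
\end{remark}

\section{Concluding remarks}

Univalence and propositional resizing can both be obtained from computation rules, for all universes at once, without losing canonicity. In particular, a closed natural number obtained in impredicative domain theory, for instance from a least fixed point constructed as an intersection, has a numeral as its value. Other reasons for working predicatively, such as validity in more models and lower proof-theoretic strength, are unaffected.

The main remaining question is normalisation, which is known for predicative cubical type theory~\cite{SA21,Ste21}. Our proof of Proposition~\ref{prop:basic} uses that a map from \(P\) to \(\Nat\) takes the same value on all witnesses. In a normalisation model these values would be normal forms of open terms, and one would need a separate argument that they do not depend on the chosen witness. We have also not treated W-types, or higher inductive types other than the truncation. Finally, markings use the axiom of choice, and it would be interesting to know whether a constructive impredicative metatheory suffices.

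\end{document}
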